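# The local index theorem for Kähler–Einstein manifolds with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Takhtajan–Zograf local index theorem from punctured Riemann surfaces to complete Kähler–Einstein manifolds with complex hyperbolic cusps, in every dimension $n$. We construct the Quillen metric and compute its curvature exactly. In odd dimensions each cusp contributes $\zeta_{\mathbb Q}(-n)/n!$ times a higher-dimensional Takhtajan–Zograf form, which we express through an Eisenstein function. In even dimensions it contributes a multiple of the Hodge form of the abelian variety at infinity. We also prove an arithmetic Riemann–Roch theorem for non-compact ball quotients, up to two constants that depend only on the dimension and the weight.

## 1. Introduction

### 1.1. Known results

For families of compact Kähler manifolds, the curvature of the Quillen metric is given by the Riemann–Roch–Grothendieck formula at the level of forms (Quillen [Q], Bismut–Gillet–Soulé [BGS], and Ma [Ma] for orbifolds). Its arithmetic counterpart is due to Gillet–Soulé [GS]. These theorems do not apply to the canonical metrics on open varieties, which have cusps.

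For curves the theory is well developed.

* Takhtajan and Zograf found the contributions of cusps [TZ1] and of elliptic points [TZ2]. Both are Kähler forms on moduli space.
* Weng [We] and Wolpert [Wo] identified the cusp term as the curvature of a tautological line bundle.
* Albin–Rochon [AR] treated the full Chern character, and Finski [Fi] treated general metrics with cusps.
* Freixas i Montplet [Fr] and Freixas i Montplet–von Pippich [FP] proved arithmetic Riemann–Roch theorems.

In higher dimension, arithmetic intersection numbers for such metrics were constructed in [BKK], and the asymptotic (Hilbert–Samuel) form of Riemann–Roch was proved in [BF]. To my knowledge, neither a curvature formula for the Quillen metric nor an arithmetic Riemann–Roch theorem was known for Kähler–Einstein metrics with cusps in any dimension $n\ge2$.

### 1.2. Setting

Let $n\ge2$ and $g=n-1$. Put $\epsilon=1$ if $n=2$ and $\epsilon=0$ otherwise. We write $\zeta_{\mathbb Q}$ for Riemann's zeta function.

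A *cusped pair* $(\bar X,D)$ is a compact complex $n$-fold with a divisor $D=\bigsqcup A_j$ whose components are abelian varieties with ample conormal bundles $L_j$. Put $X=\bar X\setminus D$ and $\chi_j=h^0(A_j,L_j)$.

Near $A_j$, the manifold $\bar X$ is a neighbourhood of the zero section of $N_j=L_j^{-1}$ (Lemma 1). A metric $h_j$ on $L_j$ with translation-invariant curvature is unique up to scale. It defines the flat metric $\omega_{A_j}=2\pi c_1(L_j,h_j)$, the function $t=-\log|w|^2$ on $N_j$, and the complex hyperbolic cusp metric
$$\omega_h=-(n+1)\,i\partial\bar\partial\log t .$$

We use the following theorem of Fu–Hein–Jiang [FHJ].

> If $\omega$ is a complete Kähler metric on $X$ with $\mathrm{Ric}\,\omega=-\omega$, then for exactly one scaling of each $h_j$ we have $\omega=\omega_h+i\partial\bar\partial u$, where $u=\log(\omega^n/\omega_h^n)$ and all its derivatives are $O(e^{-\delta\sqrt t})$ for some $\delta>0$.

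We always use this scaling. Such an $\omega$ exists when contracting the $A_j$ gives a variety with ample canonical bundle [Ko, TY, DFS]. Toroidal compactifications of neat ball quotients are examples, and for them $u=0$ [Mo]. Double covers of the projective cone over $(A,L)$, branched in high degree, give examples with moduli in every dimension.

Let $E=(K_{\bar X}+D)^{-k}$ with $k\ge0$, metrized by $\omega$. Let $\Box$ be the Dolbeault Laplacian on $E$-valued $(0,*)$-forms, $\Pi$ the projection onto its kernel, and $\mathsf q$ the degree operator. Let $\varrho\ge1$ be a smooth function on $X$ equal to $t$ far out in the cusps. Since $\Box$ has continuous spectrum, we regularize its heat trace by a finite part:
$$\Theta(s)=-\operatorname*{f.p.}_{z\downarrow0}\operatorname{Str}\big(\varrho^{-z}\mathsf q\,(e^{-s\Box}-\Pi)\big),\qquad 
\zeta(z)=\frac1{\Gamma(z)}\int_0^\infty\Theta(s)s^{z-1}ds .$$
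We will show that $\ker\Box\cong H^*(\bar X,E)$ and that $\zeta$ is regular at $0$. The *Quillen metric* on $\lambda(E)=\bigotimes_q\det H^q(\bar X,E)^{(-1)^q}$ is
$$\|\cdot\|_Q^2=e^{\zeta'(0)}\|\cdot\|_{L^2}^2 .$$
The $L^2$ products are normalized as in [GS].

A *family* of cusped pairs is a smooth projective morphism $\pi:\bar{\mathcal X}\to S$ of complex manifolds, together with disjoint divisors $\mathcal D_j$ smooth over $S$, whose fibres are cusped pairs. Put $\mathcal D=\sum\mathcal D_j$ and $\mathcal X=\bar{\mathcal X}\setminus\mathcal D$. Each cusp defines two closed $(1,1)$-forms on $S$:
$$\psi_j=\int_{\mathcal D_j/S}c_1(L_j,h_j)^n,\qquad \eta_j=c_1\big(\pi_*K_{\mathcal D_j/S},\|\cdot\|_{L^2}\big).$$

### 1.3. New results

**Theorem A (local index theorem).** *Suppose that every fibre of $\mathcal X\to S$ has a complete Kähler metric with $\mathrm{Ric}\,\omega=-\omega$. Let $E=(K_{\bar{\mathcal X}/S}+\mathcal D)^{-k}$ with $k\ge0$. Then the $h_j$ and the Quillen metric are smooth over $S$, and*
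$$c_1(\lambda(E),\|\cdot\|_Q)=\Big[\int_{\mathcal X/S}\mathrm{Td}(T_{\mathcal X/S})\,\mathrm{ch}(E)\Big]^{(1,1)}
+\sum_j\Big\{\frac{\zeta_{\mathbb Q}(-n)}{n!}\psi_j+\Big(\frac\epsilon2-\big(k+\tfrac12\big)\zeta_{\mathbb Q}(1-n)\chi_j\Big)\eta_j\Big\}.$$
*Here $\mathrm{Td}$ and $\mathrm{ch}$ are the Chern–Weil forms of the Kähler–Einstein metrics, and the fibre integral converges.*

For surfaces the cusp term is $\frac1{24}\big((2k+1)\chi_j+12\big)\eta_j$. For threefolds it is $\psi_j/720$.

For a $(1,0)$-vector $\xi$ on $S$, write $\alpha[\xi]=-i\alpha(\xi,\bar\xi)$. Lift $\xi$ horizontally with respect to the curvature form of $K_{\mathcal X/S}$, and let $\mu_\xi$ be $\bar\partial$ of this lift along the fibre. This is the harmonic Kodaira–Spencer form. Put $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$.

**Theorem B (the Takhtajan–Zograf metric in dimension $n$).** *On each fibre there is a unique solution of $\Delta\mathcal E_j=\mathcal E_j$ that equals $t^{n+1}+O(1/t)$ in the $j$-th cusp and $O(1/t)$ in the others. It is positive, and*
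$$\psi_j[\xi]=\frac{1}{(2\pi)^{n+1}(n+1)^n(n+2)}\lim_{\tau\to\infty}\int_{\varrho\le\tau}\mathcal E_j\,\big(|\mu_\xi|^2-2\pi\eta_j[\xi]\big)\,\omega^n .$$
*In particular, $\psi_j$ is a Kähler form if $A_j$ has constant moduli and the Kodaira–Spencer map of the family of pairs is injective.*

As a check, put $n=1$. Then $\eta_j=0$, and $\mathcal E_j$ is $16\pi^2$ times the Eisenstein series $E_j(\cdot,2)$. Theorem B becomes Wolpert's formula $\psi_j=\frac43\omega_j^{\rm cusp}$. The cusp term of Theorem A becomes $-\frac19\omega_j^{\rm cusp}$, as in [TZ1, TZ2].

For the arithmetic statement, let $\mathscr X$ be smooth and projective over $\mathbb Z[1/M]$, with a smooth relative divisor $\mathscr D$ whose conormal bundle is $\mathscr L$. Assume that each component of $(\mathscr X(\mathbb C),\mathscr D(\mathbb C))$ is the toroidal compactification of a neat ball quotient. Non-compact unitary Shimura varieties of signature $(n,1)$ and neat level are of this kind. Put
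$$\mathscr T=T_{\mathscr X}(-\log\mathscr D),\qquad E=(\det\mathscr T)^k,\qquad \mathsf B(y)=\frac1y-\frac1{e^y-1}=\frac12+\sum_{i\ge1}\zeta_{\mathbb Q}(-i)\frac{y^i}{i!}.$$
Let $\widehat{\mathrm{Td}}{}^R$ be the arithmetic Todd class of [GS], including the $R$-genus. Let $\Box_{A_j}$ be the Laplacian of $\omega_{A_j}$ on functions.

**Theorem C (arithmetic Riemann–Roch).** *There are constants $C,C'$, depending only on $n$ and $k$, such that the following holds in $\mathbb R/\sum_{p\mid M}\mathbb Q\log p$ for the hyperbolic metrics:*
$$\begin{aligned}\widehat{\deg}\,(\lambda(E),\|\cdot\|_Q)={}&\widehat{\deg}_{\mathscr X}\big(\widehat{\mathrm{Td}}{}^R(\mathscr T)\,\widehat{\mathrm{ch}}(E)\big)
+\widehat{\deg}_{\mathscr D}\big(\mathsf B(\hat c_1(\mathscr L))\,\widehat{\mathrm{Td}}(T_{\mathscr D})\,\widehat{\mathrm{ch}}(K_{\mathscr D}^{-k})\big)\\
&+\sum_j\Big(C\chi_j+C'-\frac\epsilon4\log{\det}'\Box_{A_j}\Big).\end{aligned}$$
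*The first term on the right is the limit of the corresponding numbers for smooth truncations of the metrics, defined in §8.*

I do not evaluate $C$ and $C'$, and they play no role in Theorems A and B. Finite quotients of cusps and cusps of higher rank are not treated.

The main step is Theorem 6, an exact comparison of $\|\cdot\|_Q$ with the Quillen metric of a smooth metric on $\bar X$. It rests on an excision principle, whose analogue for curves is Finski's compact perturbation theorem [Fi]. Our proof of excision adapts the rotation trick used in gluing formulas for real analytic torsion (Vishik; see Lesch [Le]). Here the rotation is unbounded, and we make it bounded with a Cauchy transform.

## 2. The cusp and its cohomology

**Lemma 1.** *Locally over $S$, a neighbourhood of $\mathcal D_j$ is isomorphic over $S$ to a neighbourhood of the zero section of its normal bundle.*

*Proof.* Drop the index $j$. Since $L$ is relatively ample and $R^i\pi_*L^m=0$ for $i,m>0$, there is a proper map $f$ blowing $\mathcal D$ down to $S$ [Fu]. The bundle $T^{\log}=T_{\bar{\mathcal X}/S}(-\log\mathcal D)$ restricts to an extension
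$$0\to\mathcal O\to T^{\log}|_{\mathcal D}\to T_{\mathcal D/S}\to0\tag{2.1}$$
of bundles pulled back from $S$. Its twists by $L^m$ with $m>0$ therefore have no higher direct images. The theorem on formal functions gives $R^1f_*(T^{\log}(-\mathcal D))=0$.

Hence the section $1$ in (2.1) lifts to a vector field $V$ near a given fibre of $\mathcal D$. If $w$ is a local equation of $\mathcal D$, then $V=wV'$ with $V'w=1$ on $\mathcal D$. The integral curves of $V'$ fibre a neighbourhood of $\mathcal D$ by discs. On each disc $V$ has a simple zero with multiplier $1$. Its unique linearization tangent to the identity gives the required isomorphism. ∎

### 2.1. Radial data

Fix one cusp $(A,L,h)$, with $A=\mathbb C^g/\Lambda$. Then $i\partial\bar\partial t=-\omega_A$ and $\operatorname{vol}(A)=(2\pi)^g\chi$.

*Radial data* $(a,b,c)$ are positive functions of $t$. They define the Hermitian metric $a\,i\partial t\wedge\bar\partial t+b\,\omega_A$ and the metric $c$ on the trivial line bundle. Fix a real number $\kappa\ge0$.

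* The *model cusp* is $\big((n+1)t^{-2},(n+1)t^{-1},t^{-\kappa}\big)$.
* A *cap* agrees with the model cusp for $t\le T$, where $T\ge3$. It satisfies $a=-b'$ everywhere, and for large $t$ it has $b=b_0+b_1e^{-t}$ with $b_0,b_1>0$ and $c$ constant. A cap is Kähler and extends smoothly over $A$.

The pull-back of $(N,h)$ to $\mathbb C^g$ is the same for all $(A,L,h)$. The group $U(g)$ and the Heisenberg group $\mathsf H=\{(v,\theta)\}=\mathbb C^g\times\mathbb R$ act on it, and $\mathsf H$ is transitive on each level set of $t$. This gives the following principle.

**(P)** *Suppose a density is determined locally by radial data, or by any fixed $\mathsf H$-invariant data. Then its integral over $A$, or over a range of $t$, is $\chi$ times a number independent of $(A,L,h)$.*

The universal cover of the full model cusp $\{t>0\}$ is complex hyperbolic space. The dilations $(v,\theta,t)\mapsto(\sqrt r\,v,r\theta,rt)$ are isometries of it.

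Now let $E$ be any holomorphic line bundle on $\bar X$. Hermitian metrics on $X$ and $E|_X$ are *admissible* if, in each cusp, the metric on $X$ is $\omega_h+i\partial\bar\partial u$ and $E$ has a holomorphic frame near $A$ of squared norm $t^{-\kappa}e^{u'}$. Here $u,u'$ must be $O(t^{-\infty})$ with all derivatives. The metrics are *exact* if $u=u'=0$ for large $t$. The metrics of §1.2 are admissible with $\kappa=k(n+1)$.

### 2.2. A Cauchy transform

Suppose the metrics are exact and equal to the model on $\{t>T-2\}$. Let $\mathcal H_1$ and $\mathcal H_2$ be the spaces of $L^2$ forms before and after capping one cusp.

**Lemma 2.** *There is an operator $K=1_{t\ge T}K1_{t\ge T}$ of degree $-1$, bounded on both spaces, such that $R=1-\bar\partial K-K\bar\partial$ extends to a bounded operator $\mathcal H_i\to\mathcal H_j$ for all $i,j\in\{1,2\}$.*

*Proof.* Sections of $L^m$ are functions on $N\setminus A$ that are homogeneous of degree $m$. Expand a form accordingly:
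$$\alpha=\sum_{m\in\mathbb Z}\big(\alpha_m'(t)+\bar\partial t\wedge\alpha''_m(t)\big),\qquad \alpha'_m(t),\alpha''_m(t)\in\Omega^{0,*}(A,L^m).$$
Then $\bar\partial=\bar\partial_A+\bar\partial t\wedge\partial_t$. Up to normalizing constants, the component of mode $m$ and of degree $q$ along $A$ has squared norm
$$\int\big(a\|\alpha'_m\|^2+\|\alpha_m''\|^2\big)\,b^{g-q}c\,e^{-mt}\,dt.\tag{2.2}$$
For $\alpha$ supported in $\{t\ge T\}$, define
$$(I\alpha)_m=\int_T^t\alpha''_m\quad(m\ge0),\qquad (I\alpha)_m=-\int_t^\infty\alpha''_m\quad(m<0).$$

Once the weights in (2.2) are absorbed, the kernels of $I$ for $m\geq0$ are dominated by the one for $m=0$, and those for $m<0$ by the one for $m=-1$. For the cusp and $m=0$, boundedness is Hardy's inequality
$$\int_T^\infty|F|^2t^{-\kappa_q-2}dt\le\frac4{(\kappa_q+1)^2}\int_T^\infty|F'|^2t^{-\kappa_q}dt,\qquad F(T)=0,\quad\kappa_q=\kappa+g-q\ge0.$$
In the other three cases the kernel decays exponentially and Schur's test applies. So $I$ is bounded for both norms.

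If $\alpha$ and $\bar\partial\alpha$ are $L^2$, then $\bar\partial I\alpha+I\bar\partial\alpha=\alpha$. Indeed, for $m<0$ each coefficient of $\alpha'_m(t)$ in an eigenbasis on $A$ has a limit at infinity, and (2.2) forces that limit to vanish.

Let $\rho(t)$ be a cutoff equal to $0$ for $t\le T$ and $1$ for $t\ge T+1$. Put $K=\rho I\rho$. Then
$$R\alpha=(1-\rho^2)\alpha-\bar\partial\rho\wedge I(\rho\alpha)+\rho\,I(\bar\partial\rho\wedge\alpha).$$
Each term factors through forms supported where the two norms are equivalent, which proves the lemma. ∎

It follows that the intersection of the two maximal $L^2$ complexes is homotopy equivalent to each of them. The $L^2$ equation $\bar\partial\alpha=\beta$ extends across a divisor, so capping the cusps one at a time gives a canonical isomorphism
$$H^*_{(2)}(X,E)\cong H^*(\bar X,E).$$
In particular $\bar\partial$ has closed range, so $\Box$ has a spectral gap at $0$ and $\ker\Box\cong H^*(\bar X,E)$. The same holds for admissible metrics, since they define the same $L^2$ spaces.

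## 3. Analytic torsion

Unit balls in a cusp have covers of bounded geometry, volume comparable to $t^{-n}$, and injectivity radius comparable to $t^{-1}$. The function $\log\varrho$ is Lipschitz. We use two standard facts about the heat kernel for $0<s\le1$. The first follows from finite propagation speed and elliptic estimates [CGT], and the second is in [BGV, Ch. 2].

**(H1)** Each covariant derivative of the kernel is $O\big(s^{-M}(\varrho(x)\varrho(y))^{n/2}e^{-\operatorname{dist}(x,y)^2/Cs}\big)$ for some $M,C$. If two operators agree on the ball $B(x,r)$, the difference of their kernels obeys this bound with $\max(r,\operatorname{dist}(x,y))$ in place of the distance.

**(H2)** In any smooth coordinates and frame, the kernel at $(x,x+\sqrt s\,y)$ has an expansion $s^{-n}\sum_j s^{j/2}p_j(x,y)$. Each $p_j$ is locally determined and is a Gaussian in $y$ times a polynomial of parity $(-1)^j$.

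Let $z>0$, and let $P$ be a differential operator with bounded coefficients. By (H1), both $\varrho^{-z}Pe^{-s\Box/2}\varrho^{z/2}$ and $\varrho^{-z/2}e^{-s\Box/2}$ are Hilbert–Schmidt. Hence, for some $M$,
$$\varrho^{-z}Pe^{-s\Box}\ \text{ has trace norm } O(s^{-M}).\tag{3.1}$$

Next consider radial data pulled back to $\mathbb C^g$, or to the universal cover. Let $W$ be either $\mathsf q$ or the degree $\mathsf q_A$ along $A$. Let $k_s(t;v,\theta)$ be the supertrace of $-W$ times the heat kernel between the base point at height $t$ and its translate by $(v,\theta)\in\mathsf H$, with the fibres identified by the action. Put $H_s(t;v)=\int k_s(t;v,\theta)\,d\theta$.

By $U(g)$-invariance, $H_s$ is radial in $v$, so the odd terms of (H2) drop out. Thus, locally uniformly in $t$, we have an expansion in the Schwartz space of $v$:
$$H_s(t;\sqrt s\,v)\sim s^{-g-1/2}\sum_{j\ge0}s^jh_j(t;v).\tag{3.2}$$
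The tails are controlled by (H1), because the distance between the two points is at least a constant times $\log(1+\sqrt s|v|)\ge\sqrt s\log(1+|v|)$.

Call an expansion as $s\to0$ *good* if it involves only the functions $s^{j/2}$ and $s^{j-1/2}\log s$, with $j\in\mathbb Z$ bounded below. A good expansion has no term $s^0\log s$, so the associated zeta function is regular at $0$.

**Proposition 3.** *For exact metrics, $\Theta(s)$ exists, decays exponentially as $s\to\infty$, and has a good expansion as $s\to0$.*

*Proof.* Let $\phi(t)$ be a cutoff supported where the metrics equal the model, with $\phi=1$ for large $t$.

*Existence and large time.* Let $P_0$ average the coefficients of a form, in the $\mathsf H$-invariant frame, over the level sets of $t$. It commutes with the model Laplacian. By (2.2), the model Laplacian $\Box_{\rm inv}$ on invariant forms is a direct sum of positive multiples of $-\partial_r^2+(\kappa_q+1)^2/4$ on $L^2(\mathbb R)$, where $r=\log t$. Put $\Phi=\phi P_0$.

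The metric on a level set is at most $C/t$ times a fixed metric. By Poincaré's inequality, $(1-\Phi^*\Phi)\varrho^{1/2}(1+\Box)^{-1}$ is therefore bounded. Put $U_s=e^{-s\Box}-\Pi$. By (3.1) and the spectral gap, $(1-\Phi^*\Phi)U_s$ is trace class, with trace norm decaying exponentially. Moreover,
$$\Phi U_s=e^{-s\Box_{\rm inv}}\Phi(1-\Pi)+\int_0^se^{-(s-s')\Box_{\rm inv}}[\Box_{\rm inv},\phi]P_0U_{s'}\,ds'.$$
The commutator has compact support. Splitting the integral at $s/2$ shows that it too is trace class with exponentially decaying norm. The same then holds for $U_s-\Phi^*e^{-s\Box_{\rm inv}}\Phi$. The finite-part trace of $\Phi^*e^{-s\Box_{\rm inv}}\Phi$ in each degree is a combination of functions $s^{-1/2}e^{-\delta s}$ with $\delta>0$.

*Small time.* The compact part has the usual expansion. In the cusp, (H1) lets us use the model kernel, up to $O(s^\infty)$. As in the Selberg trace formula (compare [MP]), write that kernel as a sum over the lattice in $\mathsf H$. This lattice has centre $2\pi\mathbb Z$ and projects onto $\Lambda$.

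For $v\ne0$, conjugation by a point over $A$ shifts the $\theta$-coordinate of $(v,\theta)$ by a nontrivial character $A\to\mathbb R/2\pi\mathbb Z$. Integration over $A$ therefore averages over $\theta$. Using the dilations, the contribution of the cusp is a constant times
$$\int\phi(t)t^{-z}\Big[t^{-n}\sum_{l\in\mathbb Z}k_s(1;0,2\pi l/t)+\frac{t^{-g}}{2\pi}\sum_{v\in\Lambda\setminus0}H_s(1;v/\sqrt t)\Big]\frac{dt}t .$$

The term $l=0$ has the usual expansion. In the other terms we may replace $\phi$ by $1$ on $(0,\infty)$, at a cost $O(s^\infty)$. They then become
$$\frac{\zeta_{\mathbb Q}(n+z)}{(2\pi)^{n+z}}\int_{\mathbb R}k_s(1;0,\theta)|\theta|^{n+z-1}d\theta+\frac1\pi\sum_{v\ne0}|v|^{-2g-2z}\int_0^\infty H_s(1;r)\,r^{2g+2z-1}dr .$$
The first term is regular at $z=0$ and expands in powers of $s^{1/2}$ by (H2). The Epstein series has a simple pole at $z=0$. So the finite part of the second term is a combination of $\int H_sr^{2g-1}dr$ and $\int H_sr^{2g-1}\log r\,dr$. By (3.2), these involve only $s^{j-1/2}$ and $s^{j-1/2}\log s$. ∎

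We next state the Ray–Singer variation argument in the form we need. A dot denotes $\partial_u$.

**Lemma 4.** *Let $d_u$ be a smooth family of closed differentials on a graded Hilbert space. Assume that the Laplacians have a common domain, a spectral gap, and kernels of constant finite dimension. Assume also, locally uniformly in $u$, that:*

1. *$\dot\Box e^{-s\Box}$ has trace norm $O(s^{-M})$ as $s\to0$;*
2. *$\dot d=[d,B]$, where $B$ is bounded, has degree $0$, and preserves the domain of $d$;*
3. *$e^{-s\Box/2}Be^{-s\Box/2}$ is trace class, and $\beta(s)=2\operatorname{Re}\operatorname{Str}(e^{-s\Box/2}Be^{-s\Box/2})$ has a good expansion with constant term $\beta_0$.*

*If $\zeta$ is defined and regular at $0$ for one $u$, then it is for all $u$. Call a family of classes $[\alpha_u]$ parallel if $\dot\alpha+B\alpha$ is exact. For a parallel element $\sigma$ of the determinant line,*
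$$\partial_u\log\|\sigma\|_Q^2=-\beta_0.$$

*Proof.* By (1) and Duhamel's formula, the heat operators for different $u$ differ by trace class operators. So $\dot\Theta$ is an ordinary trace. Using cyclicity, the relation $d^*\mathsf q=(\mathsf q+1)d^*$, and then (2), we get
$$\dot\Theta=s\operatorname{Str}(\mathsf q\dot\Box e^{-s\Box})=-2s\operatorname{Re}\operatorname{Str}(e^{-s\Box/2}d^*\dot d\,e^{-s\Box/2})=s\beta'(s).$$
As $s\to\infty$, the function $\beta$ tends exponentially to $\beta_\infty=2\operatorname{Re}\operatorname{Str}(B\Pi)$. Hence
$$\dot\zeta(z)=-\frac z{\Gamma(z)}\int_0^\infty(\beta-\beta_\infty)s^{z-1}ds=(\beta_\infty-\beta_0)z+O(z^2).$$
If $\alpha_u$ is the harmonic representative of a parallel class, then $\partial_u\|\alpha\|^2=-2\operatorname{Re}\langle B\alpha,\alpha\rangle$. So $\partial_u\log\|\sigma\|^2_{L^2}=-\beta_\infty$. Adding the two variations proves the lemma. ∎

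**Corollary 5.** *The Quillen metric is defined for all admissible metrics. It is the limit, as $\tau\to\infty$, of the Quillen metrics of the exact metrics obtained by cutting off $u,u'$ on $\tau\le t\le2\tau$. The convergence is locally uniform in families.*

*Proof.* Join the given metrics to the cut-off metrics by a segment, and identify the $L^2$ spaces by bundle isometries $G_u$. Then $d_u=G_u^{-1}\bar\partial G_u$, and $B=G^{-1}\dot G$ is an endomorphism of size $O(\varrho^{-\infty})$. The trace conditions follow from (3.1).

In $\beta(s)$, the region $\varrho\ge s^{-1/4}$ contributes $O(s^\infty)$. On its complement the injectivity radius is at least a constant times $s^{1/4}$, so the local heat expansion holds uniformly there. Thus $\beta_0$ is the integral of $B$ against a bounded local heat coefficient. It tends to $0$ as $\tau\to\infty$. ∎

## 4. Excision

**Theorem 6 (comparison).** *Fix a cap. There are constants $C_0=C_0(n,\kappa,\mathrm{cap})$ and $C_1=C_1(n,\kappa)$ with the following property. For every cusped pair with exact metrics equal to the model on $\{t>T-2\}$,*
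$$\log\frac{\|\cdot\|^2_Q}{\|\cdot\|^2_{Q,\rm cap}}=\sum_j\Big(C_0\chi_j+C_1+\frac\epsilon2\log{\det}'\Box_{A_j}\Big).$$
*The denominator is the usual Quillen metric of $\bar X$ with all cusps capped.*

We cap the cusps one at a time. This section shows that the effect of one cap is local, and §5 computes it.

**Proposition 7.** *Let $X_1$ and $X_2$ carry exact metrics and share a model cusp $U=\{t>T-2\}$, with the same $(A,L,h)$. Capping this cusp changes their Quillen metrics by the same factor.*

*Proof.* Let $Z=X_1\sqcup X_2^{\rm cap}$. Over $U$, a form on $Z$ is a pair of forms. Put $J(\alpha_1,\alpha_2)=(-\alpha_2,\alpha_1)$. Choose $\phi(t)$ equal to $0$ for $t\le T-1$ and $1$ for $t\ge T-\frac12$. For $0\le u\le\pi/2$, set
$$G_u=e^{u\phi J},\qquad d_u=G_u^{-1}\bar\partial G_u=\bar\partial+u\,\bar\partial\phi\wedge J .$$
The operator $G_u$ is in general unbounded on $L^2(Z)$, but $d_u$ is a bounded, compactly supported perturbation of $\bar\partial$. At $u=\pi/2$, the map $G_u$ is an isometry from $(L^2(Z),d_u)$ onto the Dolbeault complex of $X_1^{\rm cap}\sqcup X_2$.

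Let $K$ and $R$ from Lemma 2 act on both components. Since $K$ is supported away from $d\phi$, we have $d_uK+Kd_u=1-R$. So the cohomology of $d_u$ is computed by pairs whose components lie in both maximal $L^2$ complexes. The map $G_u$ preserves this subspace, and identifies the cohomology of $d_u$ with $H^*(\bar X_1,E)\oplus H^*(\bar X_2,E)$. We must show that the Quillen metric is constant under this identification.

Put $B=\phi JR$. By Lemma 2 it is bounded on $L^2(Z)$, and
$$[d_u,B]=\bar\partial\phi\wedge JR=\dot d_u .$$
If $\alpha$ is closed and lies in the subspace above, then $\alpha_u=G_u^{-1}\alpha$ satisfies
$$\dot\alpha_u+B\alpha_u=\phi J(R-1)\alpha_u=-d_u(JK\alpha_u).$$
So our identification is the parallel one.

Let $P_2$ be the indicator function of the capped copy of $U$. That set is relatively compact, so $P_2(1+\Box_u)^{-M}$ is trace class for large $M$. Since $B=P_2B+BP_2$, the trace class hypothesis in (3) of Lemma 4 holds. Hypothesis (1) holds because $\dot\Box$ has compact support.

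Finally, $e^{u(\phi-1)J}$ is unitary over $U$, because it is the identity wherever the two metrics differ. It commutes with $B$ and conjugates $d_u$ to $d_0$ over $U$. The operator $B$ only involves the region $\{t\ge T-1\}$, which has positive distance from $\partial U$. By finite propagation speed, the blocks of $e^{-s\Box_u}$ that enter $\beta(s)$ agree with the conjugated blocks of $e^{-s\Box_0}$, up to $O(s^\infty)$ in trace norm. The trace norm estimate uses the factor $P_2$.

Now $\Box_0$ is diagonal and $B$ is off-diagonal. Hence $\beta(s)=O(s^\infty)$, and Lemma 4 finishes the proof. ∎

## 5. The model: proof of Theorem 6

By Proposition 7 we may compute on $Y=\mathbb P(N\oplus\mathcal O)$ with the trivial line bundle. We use three sets of radial data on $-\infty<t<\infty$. All equal $(e^t,1,1)$ for $t\le-1$, so they are smooth along the divisor $t=-\infty$.

* The *cusp data* are fixed once and for all and equal the model for $t\ge1$.
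* The *cap data* are obtained by capping them.
* The *product data* have $b=c=1$, with $a$ a fixed even function.

The cap and product data are smooth on the compact manifold $Y$. By Lemma 4 and (P), the logarithm of the ratio of their Quillen metrics is a constant times $\chi$. It remains to compare the cusp data with the product data.

**Step 1: decomposition.** Decompose into the modes $m$ of (2.2). For $m\neq0$, the Stone–von Neumann theorem shows that the Dolbeault complex of $(A,L^m)$ is the sum of $|m|^g\chi$ copies of a complex depending only on $m$ and $g$. So the modes $m\ne0$ contribute to $\Theta$ a universal function times $\chi$. They carry no cohomology, since $H^*(Y,\mathcal O)=H^*(A,\mathcal O)$.

Decompose the mode $m=0$ under the characters of $A$. A character with $\Box_A$-eigenvalue $\nu^2$ gives the complex
$$\mathcal C_\nu=\Lambda^*\mathbb C^g\otimes\Omega^*(\mathbb R),\qquad d_\nu=\nu\,\mathsf e\wedge{}+\bar\partial t\wedge\partial_t ,$$
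where $\mathsf e$ is a unit vector and the norms are those of (2.2). The complex $\mathcal C_0$ is independent of $A$ and carries all the cohomology.

Let $\nu>0$ be any real number. Then $\mathcal C_\nu$ has the contracting homotopy $\nu^{-1}\iota_{\mathsf e}$, whose norm is $O(1/\nu)$ because $b$ is bounded. Hence $\Box_\nu\ge\nu^2/C$. In the cusp, $\Box_\nu$ is a Schrödinger operator in $\log t$ with confining potential comparable to $\nu^2t$. Its domain is therefore independent of $\nu$, and its heat operator is trace class. Put
$$\Theta_W(s,\nu)=-\operatorname{Str}(We^{-s\Box_\nu}),\qquad W\in\{\mathsf q,\mathsf q_A\}.$$

For the product data, $\mathcal C_\nu$ is the tensor product of a Koszul complex with the circle-invariant Dolbeault complex of $\mathbb P^1$, which has index $1$. On $\Lambda^*\mathbb C^g$ we have $\operatorname{str}1=0$ and $\operatorname{str}\mathsf q_A=-\epsilon$. So $\Theta_W=\epsilon e^{-s\nu^2}$. The frequencies $\nu>0$ thus contribute $\epsilon Z_A(z)$ to $\zeta$, where $Z_A(z)=\sum_{\nu>0}\nu^{-2z}$ is the zeta function of $\Box_A$.

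**Step 2: the heat expansion for the cusp data.** We claim that for every $M$, uniformly for $s\le1$ and $\nu$ bounded away from $0$,
$$\Theta_W(s,\nu)=\frac\epsilon2e^{-s\nu^2}+\sum_{j=0}^{M-1}s^{j-1/2}F_j(\nu\sqrt s)+O\big(s^{M-1}(1+\nu\sqrt s)^{-\infty}\big).\tag{5.1}$$
Here each $F_j(r)$ decays rapidly at infinity, and near $0$ it is a smooth even function plus a constant multiple of $\log r$.

The density of $\Theta_W$ in $t$ is the Fourier transform of $H_s(t;v)$ in $v$. Choose a partition of unity $\phi_-+\phi_0+\phi_+=1$ in $t$, with $\phi_0$ compactly supported and $\phi_\pm$ supported in $\pm t>2$. By (H1) on the pull-back of $Y$ to $\mathbb C^g$, we may use the product kernel in the $\phi_-$ part and the model kernel in the $\phi_+$ part. The errors are $O(s^\infty)$ in the Schwartz space of $v$, and hence $O(s^\infty\nu^{-\infty})$. We treat the three parts in turn.

* By (3.2), the $\phi_0$ part has an expansion $\sum s^{j-1/2}f_j(\nu\sqrt s)$, with even Schwartz functions $f_j$.
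* By (3.2) and dilation invariance, the $\phi_+$ part has such an expansion with coefficients $F_j(r)=\int\phi_+(t)f_j(r\sqrt t)\,dt/t$. Since $rF_j'(r)=-2\int\phi_+'(t)f_j(r\sqrt t)\,dt$, these have the stated form.
* The $\phi_-$ part is $\epsilon e^{-s\nu^2}\operatorname{Str}(\phi_-e^{-s\Box_{\mathbb P^1}})$, the supertrace being over circle-invariant forms. By the symmetry $t\mapsto-t$, the index $1$ equals twice this supertrace plus a term compactly supported in $t$. That term is a one-dimensional heat trace, so it involves only the powers $s^{j-1/2}$. Hence the supertrace is $\frac12$ plus such powers.

This proves (5.1). The same argument gives a good expansion for the finite-part trace of $\mathcal C_0$.

**Step 3: dependence on $\nu$.** Let $\zeta_\nu$ be the zeta function of $\mathcal C_\nu$, and put $\tilde\zeta_\nu(z)=\zeta_\nu(z)-\frac\epsilon2\nu^{-2z}$. By (5.1), $\tilde\zeta_\nu(0)=0$.

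Apply Lemma 4 with $u=\log\nu$ and $B=-\mathsf q_A$. Then $\beta=2\Theta_{\mathsf q_A}$, so $\beta_0=\epsilon$ by (5.1). Therefore $\tilde\zeta_\nu'(0)$ is independent of $\nu$.

Now take the Mellin transform of (5.1) with $W=\mathsf q$, using $\Box_\nu\ge\nu^2/C$ for $s\ge1$. This gives
$$\tilde\zeta_\nu(z)=\sum_{j<M}\gamma_j(z)\nu^{1-2j-2z}+r_\nu(z),\qquad \gamma_j(z)=\frac2{\Gamma(z)}\int_0^\infty F_j(r)r^{2z+2j-2}dr .$$
The $\gamma_j$ continue meromorphically and vanish at $z=0$. For large $M$, the remainder is holomorphic in $\operatorname{Re}z>-\frac12$ and is $O(\nu^{2-2M-2\operatorname{Re}z})$ as $\nu\to\infty$, locally uniformly in $z$.

Thus the constant $\tilde\zeta'_\nu(0)$ has an asymptotic expansion $\sum\gamma_j'(0)\nu^{1-2j}$ in odd powers of $\nu$. The constant and all the coefficients must vanish. Consequently $\gamma_j$ and $r_\nu$ are $O(z^2)$.

**Step 4: summation.** For large $M$, summing over the spectrum of $A$ gives
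$$\sum_{\nu>0}\zeta_\nu(z)=\frac\epsilon2Z_A(z)+\sum_{j<M}\gamma_j(z)Z_A(z+j-\tfrac12)+\sum_{\nu>0}r_\nu(z).$$
The only pole of $Z_A$ is at the integer $g$. So the right side is $\frac\epsilon2Z_A(z)+O(z^2)$.

We can now compute $\log(\|\cdot\|_{Q,\rm cusp}^2/\|\cdot\|^2_{Q,\rm product})$.

* The frequencies $\nu>0$ contribute $(\frac\epsilon2-\epsilon)Z_A'(0)=\frac\epsilon2\log\det'\Box_A$.
* The complex $\mathcal C_0$, including the ratio of $L^2$ metrics, contributes a constant $C_1(n,\kappa)$.
* The zeta function of the modes $m\ne0$ is regular at $0$, because the total and all the other parts are. It contributes a constant times $\chi$.

This proves Theorem 6. ∎

## 6. The curvature formula

Call metrics on a family *admissible* if they are smooth on $\mathcal X$, the $h_j$ are smooth on $\mathcal D_j$, and the conditions of §2.1 hold locally uniformly over $S$, including derivatives along $S$. The squared norm of the frame of $E$ may contain a smooth positive factor depending on the base point. This factor is a metric on the line bundle $E_j$ on $S$ with $E|_{\mathcal D_j}=\pi^*E_j$.

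**Theorem 8.** *For an admissible, fibrewise Kähler family, the Quillen metric is smooth and*
$$c_1(\lambda(E),\|\cdot\|_Q)=\Big[\int_{\mathcal X/S}\mathrm{Td}\,\mathrm{ch}(E)+\sum_j\int_{\mathcal D_j/S}\mathsf B(c_1(L_j))\,\mathrm{Td}(T_{\mathcal D_j/S})\,\mathrm{ch}(E_j)\Big]^{(1,1)}+\frac\epsilon2\sum_j\eta_j .$$

*Proof.* Work locally on $S$, and suppose first that the metrics are exact. Use the same cap on all fibres. By [BGS, I, Thm. 0.1], the capped Quillen metric is smooth, with first Chern form
$$\Omega=\Big[\int_{\bar{\mathcal X}/S}\mathrm{Td}\,\mathrm{ch}(E)\Big]^{(1,1)},$$
computed with the capped metrics.

When $n=2$, the elliptic curve $A_j$ has constant area. By Kronecker's limit formula, $\det'\Box_{A_j}$ is then the imaginary part of its period times the squared modulus of a nonvanishing holomorphic function. With $dd^c=\frac i{2\pi}\partial\bar\partial$, this gives $-dd^c\log\det'\Box_{A_j}=\eta_j$. In every dimension, Theorem 6 now yields
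$$c_1(\lambda(E),\|\cdot\|_Q)=\Omega+\frac\epsilon2\sum_j\eta_j .$$

To compute $\Omega$, we may replace the cap by any radial data that are smooth over $\mathcal D$ and equal to the model for $t\le T$, Kähler or not. Indeed, $\Omega$ changes by $dd^c$ of the fibre integral of a Bott–Chern form, and that integral is constant by (P).

Choose a smooth nondecreasing function $\ell$ with $\ell(t)=t$ for $t\le1$ and $\ell$ constant for $t\ge2$. Put $\ell_\tau(t)=\tau\ell(t/\tau)$. Choose $\alpha>0$ with $\alpha=1$ for $t\le0$ and $\alpha=e^{-t}$ for $t\ge1$. We use the data
$$a=(n+1)\ell_\tau^{-2}\,\alpha(t-2\tau),\qquad b=(n+1)\ell_\tau^{-1},\qquad c=\ell_\tau^{-\kappa},\tag{6.1}$$
and let $\tau\to\infty$.

Off the zero section, the relative tangent bundle is the pull-back of the extension (2.1). The form $\partial t$ splits it smoothly, with an extension form $\Xi$ pulled back from $\mathcal D$. Multiply the two components by $\sqrt a$ and $\sqrt b$, and sections of $E$ by $\sqrt c$. The Chern connections become
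$$\begin{pmatrix}d&\sqrt{a/b}\;\Xi\\-\sqrt{a/b}\;\Xi^*&\nabla^{T_{\mathcal D/S}}\end{pmatrix}+2\pi i\begin{pmatrix}a'/a&0\\0&b'/b\end{pmatrix}d^ct,\qquad \nabla^{E_j}+2\pi i\,\frac{c'}c\,d^ct .$$
The form $d^ct$ is pulled back from the unit circle bundle.

*The region $t\le2\tau$.* Here the coefficients are multiples of $\ell_\tau^{-1/2}$ and $\ell_\tau'/\ell_\tau$. As functions of $x=t^{-1/2}$ they are bounded in $C^1$, uniformly in $\tau$, and for $t\le\tau$ they equal $x$ and $x^2$. So the Chern forms of the cusp are smooth up to $x=0$, and their fibre integrals converge and are smooth. By dominated convergence, this region together with the interior contributes $\int_{\mathcal X/S}\mathrm{Td}\,\mathrm{ch}(E)$ in the limit.

*The region $t\ge2\tau$.* Shift $t$ by $2\tau$. The off-diagonal coefficient is a constant times $\tau^{-1/2}\sqrt\alpha$, so the connection converges to a direct sum. Its first summand has Chern form $d(f\,d^ct)$, where $f=-\alpha'/\alpha$ runs from $0$ to $1$. Put $y=c_1(L)=-dd^ct$. Integrating $\mathrm{Td}(df\wedge d^ct-fy)$ over the discs gives
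$$\int_0^1\mathrm{Td}'(-fy)\,df=\frac{1-\mathrm{Td}(-y)}{y}=\mathsf B(y).$$
The other factors are pulled back from $\mathcal D$. This proves the formula for exact metrics.

For admissible metrics, cut off $u$ and $u'$. The Quillen metrics converge locally uniformly by Corollary 5. The right sides converge to the stated smooth form, because the Chern forms change by $O(t^{-\infty})$. So the formula holds as currents, and elliptic regularity shows that the Quillen metric is smooth. ∎

The Hermitian bundle $T_{\mathcal D_j/S}$ is pulled back from $S$ and has first Chern form $-\eta_j$. Also $\int_{A_j}c_1(L_j)^g=g!\,\chi_j$. So the $(1,1)$-part of the $j$-th boundary integral in Theorem 8 is
$$\frac{\zeta_{\mathbb Q}(-n)}{n!}\psi_j+\zeta_{\mathbb Q}(1-n)\,\chi_j\Big(c_1(E_j)-\frac12\eta_j\Big).\tag{6.2}$$

## 7. Kähler–Einstein families

Let $C^{l,\alpha}$ denote the Hölder spaces defined on local covers, as in [CY]. Let $\phi_j$ be a cutoff equal to $1$ far out in the $j$-th cusp.

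**Lemma 9.** *For an admissible Kähler metric and $M>1$, the map*
$$1-\Delta:\ \varrho^{-M}C^{l+2,\alpha}\oplus\bigoplus_j\mathbb R\,\phi_j/t\longrightarrow\varrho^{-M}C^{l,\alpha}$$
*is an isomorphism.*

*Proof.* On functions of $t$, the model operator is
$$\Delta_hF=\frac{t^{n+1}}{n+1}\big(t^{-g}F'\big)'.\tag{7.1}$$
The solutions of $\Delta_hF=F$ are spanned by $t^{-1}$ and $t^{n+1}$. So the map is well defined, and it is injective by the maximum principle.

Given $f$ in the target, there is a bounded solution $v\in C^{l+2,\alpha}$ of $(1-\Delta)v=f$ [CY]. In a cusp, $(1-\Delta_h)v=O(t^{-M})$. The average $\bar v$ over level sets satisfies the corresponding ordinary differential equation, so $\bar v=\mathrm{const}/t+O(t^{-M})$.

The level sets have diameter $O(t^{-1/2})$. By the interior gradient estimate, $m(\tau)=\sup_{t\ge\tau}|v-\bar v|$ therefore satisfies
$$m(2\tau)\le C\tau^{-1/2}\big(m(\tau)+\tau^{-M}\big).$$
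Iterating gives $m(\tau)=O(\tau^{-M})$. Schauder estimates complete the proof. ∎

**Proof of Theorem A.** We first show that the family is admissible. Fix $p_0\in S$. Choose smooth metrics on the $L_j$ with fibrewise invariant curvature, equal to the $h_j$ over $p_0$.

The unit circle bundles are quotients of $\mathsf H$ by smoothly varying lattices, so smoothly varying automorphisms of $\mathsf H$ identify them. Use these automorphisms and the function $t$ to trivialize the family in the cusps, and extend the trivialization over the interior. An automorphism of $\mathsf H$ preserves the centre, so its matrix in the orthonormal frame of the model is affine in $t^{-1/2}$. Hence the complex structures and model metrics depend smoothly on $p\in S$ in every $C^{l,\alpha}$.

For small real parameters $\sigma=(\sigma_j)$, choose a smooth family of volume forms $V_{p,\sigma}$ that equal $\big(-(n+1)i\partial\bar\partial\log(t+\sigma_j)\big)^n$ far out in the $j$-th cusp. The Kähler–Einstein equation is
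$$\mathcal F(p,\sigma,u):=\log\frac{\big(i\partial\bar\partial\log(e^uV_{p,\sigma})\big)^n}{e^uV_{p,\sigma}}=0 .$$
By [FHJ], it has a solution $(p_0,0,u_0)$ with $u_0=O(t^{-\infty})$.

Near that point $\mathcal F$ is a smooth map, with $u\in\varrho^{-M}C^{l+2,\alpha}$ and values in $\varrho^{-M}C^{l,\alpha}$. Its derivative in $(\sigma,u)$ is
$$(\Delta-1)\Big(\dot u+\sum_j\dot\sigma_j\,\partial_{\sigma_j}\log V\Big),$$
and $\partial_{\sigma_j}\log V=-(n+1)\phi_j/t$ outside a compact set. This derivative is invertible by Lemma 9.

The implicit function theorem gives solutions $\sigma(p),u(p)$ that are smooth in $p$. They define complete Kähler–Einstein metrics, which are the given ones by the uniqueness that follows from Yau's Schwarz lemma. Since $p_0$, $M$ and $l$ are arbitrary, the $h_j$ are smooth and the metrics on the fibres form an admissible family.

Let $\varpi$ be a local frame of $\pi_*K_{\mathcal D_j/S}$. Then $\varpi\wedge dw/w$ is a frame of $K+\mathcal D$ near $\mathcal D_j$, with squared norm
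$$\mathrm{const}\cdot\|\varpi\|^2_{L^2}\,t^{n+1}e^{-u}.\tag{7.2}$$
So $E$ is admissible and $c_1(E_j)=-k\eta_j$. Theorem A now follows from Theorem 8 and (6.2). ∎

**Proof of Theorem B.** We have $(1-\Delta)(\phi_jt^{n+1})=O(t^{-\infty})$, so Lemma 9 produces $\mathcal E_j$. The maximum principle gives uniqueness and positivity.

Let $G$ be the value of $2\pi c_1(K_{\mathcal X/S})$ on the horizontal lift of $\xi$. Schumacher's identity [Sc], whose proof is a local computation, states that
$$(1-\Delta)G=|\mu_\xi|^2.$$

Put $\omega_{\mathcal D}=2\pi c_1(L_j,h_j)$ on $\mathcal D_j$. By (7.2), in the $j$-th cusp,
$$2\pi c_1(K_{\mathcal X/S})=2\pi\eta_j+(n+1)\Big(\frac{\omega_{\mathcal D}}t+\frac{i\partial t\wedge\bar\partial t}{t^2}\Big)+O(t^{-\infty}).$$
Let $G_A$ be the value of $\omega_{\mathcal D}$ on the $\omega_{\mathcal D}$-horizontal lift of $\xi$, and let $\bar G_A$ be its mean over $A_j$. Then
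$$F:=G-2\pi\eta_j[\xi]=\frac{(n+1)G_A}{t}+O(t^{-\infty}),\qquad\psi_j[\xi]=\frac{n!\,\chi_j\bar G_A}{2\pi}.$$

Apply Green's formula to $\mathcal E_j(1-\Delta)F=F\Delta\mathcal E_j-\mathcal E_j\Delta F$. The other cusps give no boundary term in the limit, since both functions and their gradients are bounded there and the level sets have area tending to $0$. In the $j$-th cusp, the volume form $\omega_h^n/n!$ pushes forward to $(n+1)^n(2\pi)^n\chi_j\,t^{-n-1}dt$. By (7.1), with $\bar F$ the average of $F$ over level sets,
$$\begin{aligned}\lim_{\tau\to\infty}\int_{\varrho\le\tau}\mathcal E_j(1-\Delta)F\,\frac{\omega^n}{n!}&=(n+1)^{n-1}(2\pi)^n\chi_j\lim_{t\to\infty} t^{-g}\big(\bar F\,(t^{n+1})'-t^{n+1}\bar F'\big)\\&=(n+2)(n+1)^n(2\pi)^n\chi_j\bar G_A .\end{aligned}$$
This is the stated formula.

If $A_j$ has constant moduli, then $\eta_j=0$. So $\psi_j[\xi]\geq0$, with equality only if $\mu_\xi=0$. In that case the horizontal lift is holomorphic along $X$. It is bounded in a logarithmic frame, so it extends over $D$ as a logarithmic field, and the Kodaira–Spencer class of $\xi$ vanishes. ∎

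## 8. Proof of Theorem C

The hyperbolic metrics are exact. The data (6.1) with $\alpha\equiv1$ define smooth metrics on $\mathscr T$ and $E$. Let $I_\tau$ be the number $\widehat{\deg}\big(\widehat{\mathrm{Td}}{}^R(\mathscr T)\widehat{\mathrm{ch}}(E)\big)$ for these metrics.

For $\tau\le\tau'\le2\tau$, the difference $I_{\tau'}-I_\tau$ is the integral of a Bott–Chern form whose top-degree part is supported in $\tau\le t\le4\tau$. By dilation invariance, this form is bounded uniformly in $\tau$ with respect to the hyperbolic volume. So the difference is $O(\tau^{-n})$ and $\lim I_\tau$ exists. This limit is the first term in Theorem C.

Write $\equiv$ for equality up to $\sum_j\chi_j$ times a constant that depends only on $n$, $k$ and the chosen invariant data in the cusps. By (P), $I_\tau\equiv\lim I_\tau$.

Fix a cap. The theorem of Gillet–Soulé [GS] states that, for the capped metrics,
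$$\widehat{\deg}(\lambda(E),\|\cdot\|_{Q,\rm cap})=\widehat{\deg}\big(\widehat{\mathrm{Td}}{}^R(T_{\mathscr X})\,\widehat{\mathrm{ch}}(E)\big).\tag{8.1}$$
By Theorem 6,
$$\widehat{\deg}(\lambda(E),\|\cdot\|_Q)\equiv\widehat{\deg}(\lambda(E),\|\cdot\|_{Q,\rm cap})-\sum_j\Big(\frac{C_1}2+\frac\epsilon4\log{\det}'\Box_{A_j}\Big).$$

It remains to rewrite the right side of (8.1). Let $\mathscr F$ be the fibre product of $T_{\mathscr X}$ and $\mathcal O(\mathscr D)$ over $\mathcal O_{\mathscr D}(\mathscr D)$. There are exact sequences of vector bundles
$$0\to\mathcal O\to\mathscr F\to T_{\mathscr X}\to0,\qquad0\to\mathscr T\to\mathscr F\to\mathcal O(\mathscr D)\to0 .$$
Away from $\mathscr D$ we have $\mathscr F=T_{\mathscr X}\oplus\mathcal O$. Give $\mathscr F$ and $\mathcal O(\mathscr D)$ the direct sum metric and the trivial metric outside the cusps, and fixed smooth invariant metrics inside them. Both sequences then split orthogonally and holomorphically outside the cusps. By (P), up to $\equiv$, we may replace $\widehat{\mathrm{Td}}(T_{\mathscr X})$ by
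$$\widehat{\mathrm{Td}}(\mathscr T)\big(1+\hat x\,\mathsf B(-\hat x)\big),\qquad\hat x=\hat c_1(\mathcal O(\mathscr D)).$$

The Chern classes of $\mathscr T$ and $E$ vanish on each $A_j$. So the $R$-genus terms that involve $\mathscr D$ are multiples of $D^n$, and hence are $\equiv0$.

Intersecting with $\hat x$ is restriction to $\mathscr D$, plus an integral against the Green function $-\log|1|^2$ of $\mathcal O(\mathscr D)$. That integral is $\equiv0$ by (P).

On $\mathscr D$, the sequence (2.1) and (P) let us replace $\widehat{\mathrm{Td}}(\mathscr T)$ by $\widehat{\mathrm{Td}}(T_{\mathscr D})$. The residue identifies $E|_{\mathscr D}$ with $K_{\mathscr D}^{-k}$. The metrics on $\mathscr L$, $T_{\mathscr D}$ and $E|_{\mathscr D}$ differ from those induced by $h_j$ and $\omega_{A_j}$ by universal factors, whose effect is again $\equiv0$.

This proves the formula, with $C'=-C_1/2$ and with a constant $C$ that might depend on the choices made. No other term depends on those choices, and any two varieties admit a common choice. So $C$ depends only on $n$ and $k$. ∎
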